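\documentclass[a4paper,12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{parskip}
\usepackage[colorlinks]{hyperref}

\newcommand{\B}[1]{{\mathbf #1}}
\newcommand{\C}[1]{{\mathcal #1}}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\numberwithin{equation}{section}

\newcommand\OP{\operatorname}
\newcommand\Homeo{\OP{Homeo}}
\newcommand\wid{\OP{wd}}

\title[Distortion and displacement]{Distortion and displacement in groups
of homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed connected smooth or piecewise linear manifold of
dimension at least five, with an arbitrary fundamental group. We prove
that a homeomorphism is distorted in $\Homeo_0(M)$ if and only if its
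iterates have sublinear displacement in the universal cover. We also
determine the fragmentation norm on $\Homeo_0(M)$ up to quasi-isometry.

The criterion is false in dimension three. Every closed orientable
three-manifold with positive first Betti number admits an undistorted
diffeomorphism whose iterates have bounded displacement.
\end{abstract}

\maketitle

\section{Introduction and statement of results}\label{S:intro}

Let $M$ be a closed connected smooth or piecewise linear (PL) manifold of
dimension $n$, and let $\Homeo_0(M)$ be the group of its homeomorphisms
isotopic to the identity. We fix a Riemannian or piecewise Euclidean
metric $d$ on $M$ and lift it to the universal cover $\widetilde M$. The
purpose of this paper is to find all distorted elements of $\Homeo_0(M)$
when $n\geq 5$.

Our isotopies, and their lifts to $\widetilde M$, always start at the
identity. The {\bf displacement} of $f\in\Homeo_0(M)$ is the number
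$$
\delta(f):=\inf_{(f_t)}\ \max_{x\in\widetilde M}\ d(x,\tilde f_1x),
$$
where $(f_t)$ ranges over the isotopies ending at $f$. The function
$\delta$ is symmetric and subadditive, so the {\bf stable displacement}
$$
\bar\delta(f):=\lim_{m\to\infty}\frac{\delta(f^m)}{m}
$$
is well defined.

Sections \ref{S:width}--\ref{S:factor} contain the proof of a
factorisation theorem, which is applied to distortion in Section
\ref{S:distortion}. Section \ref{S:low} deals with low dimensions.

\subsection{Distorted homeomorphisms}

An element $f$ of a group $G$ is {\bf distorted} if it belongs to a
finitely generated subgroup in which the word norms of its powers satisfy
$|f^m|=o(m)$. In particular, we count torsion elements as distorted.

On a finitely generated subgroup of $\Homeo_0(M)$ the displacement is
bounded by a multiple of the word norm. Hence a distorted homeomorphism
has $\bar\delta(f)=0$. Our main result, proved in Section
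\ref{SS:proof_main}, says that there is no other obstruction.

\begin{theorem}\label{T:main}
Let $n\geq5$. A homeomorphism $f\in\Homeo_0(M)$ is distorted in
$\Homeo_0(M)$ if and only if $\bar\delta(f)=0$.
\end{theorem}

Nothing is assumed about the fundamental group, about the regularity of
$f$, or about the rate at which $\delta(f^m)/m$ tends to zero. The next
two corollaries, proved in Section \ref{SS:corollaries}, put the criterion
in dynamical terms.

\begin{corollary}\label{C:escape}
Let $n\geq 5$ and suppose that $\pi_1(M)$ has trivial centre. Let
$\tilde f$ be the lift of $f\in\Homeo_0(M)$ which commutes with the deck
transformations. Then $f$ is undistorted in $\Homeo_0(M)$ if and only if
there is a point $x\in\widetilde M$ such that
$$
\liminf_{m\to\infty}\frac{d(x,\tilde f^mx)}{m}>0.
$$
\end{corollary}

For a closed one-form $\alpha$, Gal and K\k edra \cite{GK} consider the
pseudo-norm
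$$
\|f\|_\alpha=\sup_{x,y\in M}\Big|\int_x^y f^*\alpha-\alpha\Big|.
$$
They prove that various homeomorphisms are undistorted by showing that it
grows linearly on their powers. On tori this method turns out to detect
every undistorted element.

\begin{corollary}\label{C:torus}
Let $n\geq 5$ and let $M=\B T^b\times P$, where $P$ is simply connected
(possibly a point). The following conditions on $f\in\Homeo_0(M)$ are
equivalent.
\begin{enumerate}
\item $f$ is distorted in $\Homeo_0(M)$.
\item $\|f^m\|_\alpha=o(m)$ for each coordinate form $\alpha$ of\/ $\B T^b$.
\item All $f$-invariant Borel probability measures have the same rotation
vector with respect to a fixed lift of $f$.
\end{enumerate}
\end{corollary}

\begin{example}\label{E:nil}
The displacement cannot be replaced by the diameter of the image of a
fundamental domain, which is the quantity used for surfaces in
\cite{Militon}. Let $H$ be the five-dimensional Heisenberg group with a
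left invariant metric, let $M=\Gamma\backslash H$ be a compact quotient,
and let $f$ be the right translation by a noncentral element $g$. For
$x,y$ in a compact set we have
$$
d(xg^m,yg^m)=d(1,g^{-m}x^{-1}yg^m)=O(\sqrt m).
$$
On the other hand, the lifts of $f^m$ given by different isotopies differ
by central elements. Projecting to the abelianisation of $H$ we see that
$\bar\delta(f)>0$, so $f$ is undistorted.
\hfill $\diamondsuit$
\end{example}

\subsection{The fragmentation norm}

A {\bf contraction of duration} $w$ of a path $\gamma\colon[0,1]\to M$ is
a homotopy $H\colon[0,1]\times[0,w]\to M$ from $\gamma$ to a constant
path such that every $H(u,\cdot)$ is $1$-Lipschitz. The endpoints are
allowed to move. The {\bf width} $\wid(\gamma)$ is the infimum of the
durations of the contractions of $\gamma$.

The width $W(f_t)$ of an isotopy is the supremum of the widths of its
tracks $t\mapsto f_t(x)$. We write $W(f)$ for the infimum of the widths of
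the isotopies ending at $f$. A homeomorphism is
{\bf $\varepsilon$-small} if it moves every point by at most
$\varepsilon$. Theorem \ref{T:main} rests on the following factorisation,
whose proof is completed in Section \ref{SS:proof_factor}.

\begin{theorem}\label{T:factor}
Let $n\geq5$ and $\varepsilon>0$. There are constants $r=r(n)$ and
$C=C(M,\varepsilon)$ such that every $f\in\Homeo_0(M)$ can be written as
$$
f=X_1^{m_1}X_2^{m_2}\cdots X_r^{m_r},\qquad |m_i|\leq C\,(W(f)+1),
$$
where the homeomorphisms $X_i$ are $\varepsilon$-small.
\end{theorem}

Fix finitely many closed balls, each standard in a chart, whose interiors
cover $M$. The {\bf fragmentation norm} $\|f\|$ is the least number of
homeomorphisms, each supported in one of these balls, whose product is
$f$. Mann and Rosendal \cite{MR} showed that it represents the canonical
quasi-isometry type of the topological group $\Homeo_0(M)$.

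\begin{corollary}\label{C:norm}
If $n\geq 5$ then there is a constant $C$ such that, for all
$f\in\Homeo_0(M)$,
\begin{gather*}
C^{-1}W(f)\leq\|f\|\leq C\,(W(f)+1),\\
C^{-1}\bar\delta(f)\leq\lim_{m\to\infty}\frac{\|f^m\|}{m}
\leq C\,\bar\delta(f).
\end{gather*}
\end{corollary}

\begin{example}
If $M$ has nonpositive curvature, the geodesic homotopy shows that thewidth of a path is comparable to the diameter of its lift. So for
$n\geq 5$ the norm $\|f\|$ is quasi-isometric to the infimum of the
numbers $R$ such that $f$ is the end of an isotopy whose lifted tracks
have diameter at most $R$.
\hfill $\diamondsuit$
\end{example}

\subsection{Low dimensions}

Some restriction on the dimension is needed in all the above statements,
because in dimension three knotting gives a new source of undistorted
elements. The construction is given in Section \ref{SS:proof_three}.

\begin{theorem}\label{T:three}
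Let $M$ be a closed connected orientable three-manifold with
$H^1(M;\B Z)\neq0$. There is a diffeomorphism $f$, undistorted in
$\Homeo_0(M)$, for which the sequences $\delta(f^m)$ and $W(f^m)$ are
bounded.
\end{theorem}

Gal and K\k edra leave open whether the time-one map of a gradient flow is
distorted. For $n\geq5$ this follows at once from Theorem \ref{T:main}. In
Section \ref{SS:proof_gradient} we deduce it in all dimensions from a
criterion of Militon.

\begin{proposition}\label{P:gradient}
The time-one map of the gradient flow of a smooth function on a closed
Riemannian manifold $M$ is distorted in $\Homeo_0(M)$.
\end{proposition}

Our arguments do not decide whether Theorem \ref{T:main} holds in
dimension four, or for topological manifolds without a PL structure.

\subsection*{Historical remarks}

Distortion became a tool in the Zimmer programme through the work of
Polterovich \cite{Pol} and of Franks and Handel \cite{FH} on
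diffeomorphisms. For homeomorphisms, Calegari and Freedman \cite{CF}
showed that spheres carry no undistorted elements, and used the
fundamental group to produce such elements on other manifolds. Further
sufficient conditions for being undistorted are given in \cite{GK} and
\cite{BKMS}.

The closest predecessor of Theorem \ref{T:main} is due to Militon
\cite{Militon}. Let $f$ be a homeomorphism of a compact orientable
surface, isotopic to the identity, and let $d_m$ be the diameter of the
image of a fundamental domain under $\tilde f^m$. He proved that $f$ is
distorted if $d_m\log d_m=o(m)$, and conjectured that $d_m=o(m)$ suffices.
In view of Example \ref{E:nil}, Theorem \ref{T:main} is the correct form
of this statement in high dimensions. For the large scale geometry of
$\Homeo_0(M)$ see \cite{MR} and \cite[Section 8]{Ros}.

Several of our tools are borrowed. Widths of homotopies were studied by
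Calder and Siegel \cite{CS}, and the proof of Lemma \ref{L:width}(2) is in
the spirit of the path shortening of Nabutovsky and Rotman \cite{NR}.
Splitting an isotopy along skeleta and displacing the pieces is the method
of Burago, Ivanov and Polterovich \cite{BIP} and of Tsuboi \cite{Ts1,Ts2}.
They bound conjugation invariant norms, so they need no control of the
factors or of the conjugating maps. Obtaining such control is the main
task here. The dimension count in Lemma \ref{L:chains} is akin to the one
in radial engulfing \cite{Bing}. The estimate in Section
\ref{SS:proof_three} uses chains of disjoint surfaces, by analogy with the
fine curve graph of \cite{BHW}.

\section{The width of paths and isotopies}\label{S:width}

A smooth manifold has a PL structure, and a bi-Lipschitz change of the
metric affects only constants. So in Sections
\ref{S:width}--\ref{S:factor} we assume that $M$ is PL and that $d$ is
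piecewise Euclidean. Our reference for general position and other standard
PL facts is \cite{RS}.

\subsection{Paths}\label{SS:paths}
Embed $M$ in a Euclidean space and project straight segments to $M$ by a
PL retraction of a neighbourhood. This gives $\varepsilon_0>0$ and,
whenever $d(x,y)\leq\varepsilon_0$, a path $[x,y]$ from $x$ to $y$ which
depends continuously on $(x,y)$ and has Lipschitz constant $O(d(x,y))$.
Prefixing such paths to a contraction shows that the width is continuous
in the uniform topology.

The width of a path is at most its length, and it does not increase on
passing to a subpath. It is invariant under reparametrisation by
homeomorphisms. By continuity, it does not change when finitely many
pauses are inserted in the path.

\begin{lemma}\label{L:width}
\
\begin{enumerate}
\item
A concatenation of paths $\gamma_1,\dots,\gamma_l$ has width at most
$2\sum_i\wid(\gamma_i)$.
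\item
Let $h\colon[0,1]^2\to M$ be continuous, with $\wid h(u,\cdot)\leq w$ for
every $u$. Then
$$
\wid h(\cdot,1)\leq\wid h(\cdot,0)+4w.
$$
\item
For every $R$ there is a constant $C(R)$ with the following property. If
two paths have lifts at uniform distance at most $R$, then their widths
differ by at most $C(R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose a contraction of $\gamma_i$ of duration $w_i$, ending at a
point $c_i$. Let a point of $\gamma_i$ wait for the time
$2\sum_{j>i}w_j$. Then let it travel along the contraction to $c_i$, from
there to the initial point of $\gamma_i$, from there to $c_{i-1}$, and so
on, until it reaches the initial point of $\gamma_1$. At the junction of
$\gamma_{i-1}$ and $\gamma_i$ we have two prescriptions. They differ by an
excursion to $c_i$ and back along the same route. Insert a pause at the
junction and shrink the excursion during this pause.

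(2) Fix $w'>w$ and divide $[0,1]$ into short intervals $I_1,\dots,I_l$.
Choose $u_i\in I_i$. For $u\in I_i$, contract $h(u,\cdot)$ by first moving
it to $h(u_i,\cdot)$ along the paths $[x,y]$ and then applying a fixed
contraction of $h(u_i,\cdot)$. If the intervals are short enough, we get
contractions of duration $w'$ which depend continuously on $u\in I_i$.
Going to the end of the contraction and back, we obtain $1$-Lipschitz
paths $p_i(u;t,t')$ of duration $2w'$ from $h(u,t)$ to $h(u,t')$,
continuous in $(u,t,t')$.

Over $I_i$, move $h(\cdot,1)$ to $h(\cdot,0)$ along the paths
$p_i(u;1,0)$. At the common endpoint $u$ of $I_i$ and $I_{i+1}$, consider
the path $p_{i+1}(u;1,t)$ followed by $p_i(u;t,0)$. For $t=1$ this is
$p_i(u;1,0)$ and for $t=0$ it is $p_{i+1}(u;1,0)$, in each case up to an
excursion which can be shrunk. So the two prescriptions are homotopic,
with fixed endpoints, through $1$-Lipschitz paths of duration $4w'$.
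Inserting these homotopies in pauses gives a homotopy of duration $4w'$
from $h(\cdot,1)$ to $h(\cdot,0)$ with $1$-Lipschitz tracks.

(3) We first bound the width of a path whose lift has diameter at most
$R'$. After a deck transformation, the lift lies in a finite subcomplex
$Z\subset\widetilde M$ depending only on $R'$. A straight line homotopy to
a simplicial approximation moves it into the one-skeleton of $Z$, and this
one-skeleton is contracted in $\widetilde M$ by a fixed PL homotopy. So
the width is bounded in terms of $R'$.

Now subdivide the two given lifts into pieces of diameter at most one, and
join the corresponding division points by geodesics. Up to a deck
transformation, each resulting quadrilateral lies in a fixed finite
connected subcomplex. The fundamental group of this subcomplex is finitely
generated, so it dies in a larger finite subcomplex. Hence the
quadrilaterals bound singular discs of diameter at most some $R'=R'(R)$.
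These discs form a homotopy between the two paths whose tracks have width
bounded in terms of $R$. Apply (2).
\end{proof}

We shall use (3) freely for paths which are $\varepsilon_0$-close in $M$,
and for paths contained in one of finitely many fixed balls.

\subsection{Isotopies}

\begin{lemma}\label{L:product}
For any isotopies $(f_t)$ and $(g_t)$ we have
$$
W(f_tg_t)\leq4W(f_t)+W(g_t)\qquad\text{and}\qquad W(f_t^{-1})\leq4W(f_t).
$$
\end{lemma}

\begin{proof}
Apply Lemma \ref{L:width}(2) to $h(u,t)=f_{tu}g_u(x)$ and to
$h(u,t)=f_{(1-t)u}f_u^{-1}(x)$.
\end{proof}

The width of a path may be much larger than the diameter of its lift,
depending on the filling properties of $\pi_1(M)$. The next lemma shows
that this difference disappears under iteration. This is why Theorem
\ref{T:main} holds for every fundamental group.

\begin{lemma}\label{L:iterate}
For every $f\in\Homeo_0(M)$ we have
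$$
\liminf_{m\to\infty}\frac{W(f^m)}{m}\leq\bar\delta(f).
$$
\end{lemma}

\begin{proof}
Fix $N$ and an isotopy $(g_t)$ ending at $f^N$, and let
$D=\max_x d(x,\tilde g_1x)$. Running this isotopy $m$ times gives an
isotopy ending at $f^{Nm}$. The lifted track of $x$ stays within a
distance $R$ of the broken geodesic through the points
$x,\tilde g_1x,\dots,\tilde g_1^mx$, where $R$ depends on neither $x$ nor
$m$. Lemma \ref{L:width}(3) gives $W(f^{Nm})\leq mD+C(R)$. So the lower
limit is at most $D/N$. Take the infimum over the isotopies and let
$N\to\infty$.
\end{proof}

\section{Splitting an isotopy along skeleta}\label{S:split}

In this section and the next we assume that $n\geq5$ and put
$$
k:=\lfloor n/2\rfloor,\qquad q:=n-k,\qquad\text{so that}\quad
q\geq\max(k,3).
$$
We fix $\eta>0$ with $(n+10)\eta\leq\varepsilon_0$. The letter $C$ denotes
constants depending only on $M$ and $\eta$.

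Call an isotopy $(g_t)$ {\bf anchored} if all the $g_t$ are PL and are
equal to the identity on one neighbourhood of the $k$-skeleton of a PL
triangulation of mesh less than $\eta$.

\begin{proposition}\label{P:split}
Every $f\in\Homeo_0(M)$ is a product of an $\eta$-small homeomorphism and
the ends of $k+2$ anchored isotopies of width at most $C(W(f)+1)$.
\end{proposition}

The idea is to cut the isotopy off near a moving $k$-skeleton. The danger
is that a point may be picked up by the skeleton, carried along a track,
dropped, picked up again, and so relayed arbitrarily far. We show that in
general position this happens a bounded number of times. We also show that
the set to which a point can be relayed is so thin that it misses one of
$k+1$ fixed copies of the skeleton. This splits the cut off isotopy into
anchored ones.

\subsection{Approximation by shears}
We use two known results.

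{\bf Fragmentation} (Edwards and Kirby \cite[proof of Corollary 1.3]{EK};
see also \cite[Section 2]{MR}). Given an open cover $U_1,\dots,U_l$ of
$M$, every sufficiently small homeomorphism is a product
$h_1\cdots h_l$, where $h_i$ has compact support in $U_i$.

{\bf Approximation} (M\"uller \cite{Mu}, building on work of Connell and
Munkres). A compactly supported homeomorphism of a smooth manifold of
dimension at least five which is isotopic to a diffeomorphism is a uniform
limit of compactly supported diffeomorphisms. By the Alexander trick, this
applies to every compactly supported homeomorphism of $(-1,1)^n$.

Fix a PL triangulation $\C T$ of mesh less than $\eta/2$. Identify each
closed vertex star of its barycentric subdivision with $[-1,1]^n$ by a PL
homeomorphism, and call these stars {\bf cubes}. Their diameters are less
than $\eta$. Their interiors cover $M$ and fall into $n+1$ families of
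pairwise disjoint sets.

A {\bf shear} is a homeomorphism supported in a cube and given there by
$$
y\mapsto y+\psi(y)v.
$$
Here $v\in\B R^n$ is nonzero, and $\psi$ is a PL function with compact
support in the open cube such that $|\partial_v\psi|<1$ on each linear
piece. A shear is the end of the isotopy $y\mapsto y+t\psi(y)v$. Running
these isotopies in turn, a sequence of shears $s_1,\dots,s_N$ defines an
isotopy $(\sigma_t)_{t\in[0,N]}$ with $\sigma_j=s_j\cdots s_1$.

\begin{lemma}\label{L:shears}
For every $f\in\Homeo_0(M)$ there is a sequence of shears such that
$\max_x d(fx,\sigma_Nx)<\eta$ and $W(\sigma_t)\leq W(f)+C$.
\end{lemma}

\begin{proof}
We first check that a compactly supported homeomorphism $h$ of the open
cube is a uniform limit of products of shears. By the approximation
theorem we may assume that $h$ is a diffeomorphism. Extend it by the
identity and put $h_s(y)=s\,h(y/s)$ for $0<s\leq1$. The maps $hh_s^{-1}$
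are smoothly isotopic to the identity with compact support, and they tend
to $h$ as $s\to0$. Each of them is a product of $C^1$-small
diffeomorphisms. Changing one coordinate at a time writes such a
diffeomorphism as a product of $n$ maps $y\mapsto y+\psi(y)e_i$, where
$\psi$ is $C^1$-small and compactly supported. Finally, replace each
$\psi$ by its PL interpolation on a fine regular grid.

Now choose an isotopy $(f_t)$ of width at most $W(f)+1$ ending at $f$.
Divide $[0,1]$ so finely that on each subinterval $[t,t']$ the tracks have
diameter at most $\eta$, and $f_{t'}f_t^{-1}$ fragments with respect to
the unions of the $n+1$ families of open cubes. Each fragment is a product
of homeomorphisms supported in disjoint open cubes. Approximate these
closely by products of shears in the same cubes. During one subinterval a
point then moves in at most $n+1$ cubes. So, after reparametrisation, the
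new tracks are $\varepsilon_0$-close to the old ones, and Lemma
\ref{L:width}(3) applies.
\end{proof}

\subsection{Chains and transfers}
Let $s_1,\dots,s_N$ be shears, with cubes $Q_j$, functions $\psi_j$ and
vectors $v_j$. Let $K=K_0$ be the $k$-skeleton of $\C T$ and put
$K_j:=s_j(K_{j-1})$.

A {\bf $j$-segment} is an intersection of $Q_j$ with a line parallel to
$v_j$, provided that this intersection meets $K_{j-1}$. Equivalently it
meets $K_j$, because $s_j$ preserves such lines. The $j$-segments are
parametrised by a compact polyhedron $\C S_j\subset\B R^n/\B Rv_j$ of
dimension at most $k$. Let $\C S$ be the disjoint union of the $\C S_j$.

A sequence of points $y_i,y_{i+1},\dots,y_N$ is {\bf admissible} if for
each $j>i$ the points $y_{j-1}$ and $y_j$ either coincide or lie on a
common $j$-segment. This is a closed condition. If moreover $y_i$ lies on
an $i$-segment $\ell$, we call the sequence a {\bf chain} starting on
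$\ell$. Let $\Gamma(\ell)\subset M$ be the set of all points of all chains
starting on $\ell$. Then
$$
\C I:=\{(\ell,y)\in\C S\times M\,|\,y\in\Gamma(\ell)\}
$$
is a compact polyhedron.

A step $j>i$ of a chain is a {\bf transfer} if $y_{j-1}$ lies on a
$j$-segment containing a point of $K_{j-1}$ other than $y_{j-1}$. At a
step which is not a transfer, the definitions give
\begin{equation}\label{Eq:step}
\begin{aligned}
y_{j-1}\notin K_{j-1}&\ \Longrightarrow\ y_j=y_{j-1}\notin K_j,\\
y_{j-1}\in K_{j-1}&\ \Longrightarrow\ y_j=s_j(y_{j-1})
\ \text{ or }\ y_j\notin K_j.
\end{aligned}
\end{equation}
Thus, between transfers, a chain rides with the skeleton, then makes one
step which leaves it, and then rests. Any of these three phases may be
absent.

\begin{lemma}\label{L:chains}
After an arbitrarily small perturbation of the vectors $v_j$, every chain
has at most three transfers, and $\dim\Gamma(\ell)\leq2$ for every
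$\ell\in\C S$.
\end{lemma}

\begin{proof}
All sets below are obtained from polyhedra by Boolean operations, products
and PL maps. They are finite unions of open simplices, so their dimensions
obey the usual formula for the fibres of a map.

Let $Y_j^h$ be the set of the points $y_j$ of those chains which have made
at least $h$ transfers by the end of step $j$, and let
$Z_j^h:=Y_j^h\cap K_j$. These sets depend only on $s_1,\dots,s_j$, and
they are empty for $j=0$. Put $e_h:=k-h(q-2)$. We choose $v_1,v_2,\dots$
in turn so that every $j$-segment meets $K_j$ in a finite set and
\begin{equation}\label{Eq:dim}
\dim Z_j^h\leq e_h,\qquad\dim Y_j^h\leq e_h+1,\qquad
Y_j^h=\emptyset\ \text{ if }e_h<0.
\end{equation}
The finiteness holds as soon as $v_j$ is parallel to no simplex of
$K_{j-1}\cap Q_j$. For $h=0$ the estimates are clear, since every point of
a chain lies on a segment.

Let $h\geq1$. Consider the pairs of distinct points $x\in K_{j-1}\cap Q_j$
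and $y\in Y_{j-1}^{h-1}\cap Q_j$, and map such a pair to the direction of
$x-y$ in $\B{RP}^{n-1}$. This map is semialgebraic. Hence, for an open
dense set of vectors $v_j$, the fibre over the direction of $v_j$ has
dimension at most
$$
k+(e_{h-1}+1)-(n-1)=e_h,
$$
and is empty if $e_h<0$. Choose $v_j$ so that this holds for all
$h\leq N$.

Take a chain which has made at least $h$ transfers by the end of step $j$.
If step $j$ is a transfer, then $y_j$ lies on a segment from a family of
dimension at most $e_h$, by the choice of $v_j$. Each of these segments
meets $K_j$ in a finite set. If step $j$ is not a transfer, then by
\eqref{Eq:step} the point $y_j$ lies in $Y_{j-1}^h$ or on a $j$-segment
through $Z_{j-1}^h$. In this case it can belong to $K_j$ only if it lies
in $s_j(Z_{j-1}^h)$. This proves \eqref{Eq:dim} by induction on $j$.

Since $q\geq\max(k,3)$, we have
$$
e_4\leq8-3q<0\qquad\text{and}\qquad e_2+1\leq5-q\leq2.
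$$
So no chain has four transfers, and the points reached after at least two
transfers form a set of dimension at most two.

Let $\Gamma_0(\ell)$ be the set of points reached from an $i$-segment
$\ell$ without a transfer. As $\ell\cap K_i$ is finite, \eqref{Eq:step}
shows that $\Gamma_0(\ell)$ is contained in finitely many segments. A
point reached with exactly one transfer lies in $\Gamma_0(\ell')$ for some
segment $\ell'$ meeting $\Gamma_0(\ell)$. These segments $\ell'$ form a
family of dimension at most one. Hence such points form a set of dimension
at most two, and $\dim\Gamma(\ell)\leq2$.
\end{proof}

\begin{lemma}\label{L:avoid}
Suppose that the conclusion of Lemma \ref{L:chains} holds. There are PL
triangulations of mesh less than $\eta$, with $k$-skeleta
$L_1,\dots,L_{k+1}$, such that each set $\Gamma(\ell)$ is disjoint from at
least one $L_c$.
\end{lemma}

\begin{proof}
Put $\C B_0:=\C S$ and, once $L_c$ is chosen, put
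$$
\C B_c:=\{\ell\in\C B_{c-1}\,|\,\Gamma(\ell)\cap L_c\neq\emptyset\}.
$$
The part $\C I'$ of $\C I$ lying over $\C B_{c-1}$ is a compact polyhedron
of dimension at most $\dim\C B_{c-1}+2$. Triangulate $\C I'$ and $M$ so
that the projection $\C I'\to M$ is simplicial. Let $L_c$ be the image of
$K$ under a very small PL homeomorphism which puts it in general position
with respect to every simplex of this triangulation of $M$. The preimage
of $L_c$ in $\C I'$ then has dimension at most $\dim\C I'-q$. Therefore
$$
\dim\C B_c\leq\dim\C B_{c-1}+2-q\leq\dim\C B_{c-1}-1.
$$
Since $\dim\C B_0\leq k$, the set $\C B_{k+1}$ is empty.
\end{proof}

\subsection{Proof of Proposition \ref{P:split}}
Choose shears as in Lemma \ref{L:shears}. Perturb them as in Lemma
\ref{L:chains}, so slightly that the conclusions of Lemma \ref{L:shears}
persist, with a larger $C$. The homeomorphism $f\sigma_N^{-1}$ is
$\eta$-small, so it is enough to factor $\sigma_N$.

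By Lemma \ref{L:avoid}, the open sets
$\{\ell\,|\,\Gamma(\ell)\cap L_c=\emptyset\}$ cover $\C S$. Shrink them to
compact sets $A_1,\dots,A_{k+1}$ which still cover $\C S$. The set
$$
\Gamma_c:=\bigcup_{\ell\in A_c}\Gamma(\ell)
$$
is compact and disjoint from $L_c$.

Let $\rho>0$. For each $j$ and $c$, choose a PL function $\chi_{j,c}\geq0$
on $\B R^n/\B Rv_j$ which is supported in the $\rho$-neighbourhood of
$A_c\cap\C S_j$ and exceeds $\max|\psi_j|$ on $A_c\cap\C S_j$. Regard it
as a function on $Q_j$. For $0\leq c\leq k+1$ put
$$
\chi_j^c:=\chi_{j,1}+\dots+\chi_{j,c},\qquad
\psi_j^c:=\max\big(-\chi_j^c,\min(\psi_j,\chi_j^c)\big).
$$
Since $\chi_j^c$ is constant in the direction of $v_j$, the map
$y\mapsto y+\psi_j^c(y)v_j$ is a shear. Let $(a_t^c)_{t\in[0,N]}$ be the
isotopy defined by these shears, so that $a_t^0$ is the identity. Put
$$
g_t^c:=a_t^c\,(a_t^{c-1})^{-1},\qquad b_t:=(a_t^{k+1})^{-1}\sigma_t.
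$$
Then $\sigma_t=g_t^{k+1}\cdots g_t^1\,b_t$, and all these homeomorphisms
are PL. We show that for small $\rho$ this is the required factorisation.

We use the following observation. Two consecutive points of an orbit
$\big(a_j^c(x)\big)_{0\leq j\leq N}$ either coincide, or lie in $Q_j$ on
one line which is $\rho$-close to $\C S_j$. The same is true of an orbit
stopped at any time $t$. So every limit in $M^{N+1}$ of such sequences, as
$\rho\to0$, is admissible.

{\em The isotopy $(b_t)$ is anchored.}
The sets $A_c$ cover $\C S$, so $\psi_j^{k+1}=\psi_j$ near
$K_{j-1}\cap Q_j$. By induction on $j$, the isotopies $(a_t^{k+1})$ and
$(\sigma_t)$ agree on a neighbourhood of $K$.

{\em The isotopy $(g_t^c)$ is anchored.}
Suppose that $g_t^c$ moves a point $y=a_t^{c-1}(x)$. Then the tracks of
$x$ under $(a^c_t)$ and $(a^{c-1}_t)$ separate before time $t$, say during
step $i$. At this step they lie in $Q_i$ on a line in the support of
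$\chi_{i,c}$. By the observation, any limit of such points $y$ as
$\rho\to0$ lies on a chain starting on a segment of $A_c$, and so belongs
to $\Gamma_c$. Hence, for small $\rho$, all the $g_t^c$ are equal to the
identity on a fixed neighbourhood of $L_c$.

{\em The widths.}
Consider an admissible sequence $y_0,\dots,y_N$. It is constant until the
first step $i$ such that $y_{i-1}$ lies on an $i$-segment, and
$y_i,\dots,y_N$ is then a chain. By Lemma \ref{L:chains} and
\eqref{Eq:step}, its steps split into at most twenty consecutive blocks of
three kinds: blocks on which the sequence is constant, blocks on which
$y_j=s_j(y_{j-1})$, and single steps along a segment. Interpolate these by
constant paths, by subpaths of tracks of $(\sigma_t)$, and by straight
paths in cubes, respectively. By Lemma \ref{L:width}(1), the resulting
path has width at most $C(W(f)+1)$.

For small $\rho$, every orbit of $(a_t^c)$ is $\eta$-close to an
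admissible sequence. During one step, both the track and the interpolating
path move by less than $\eta$. So they are $3\eta$-close, and Lemma
\ref{L:width}(3) gives $W(a_t^c)\leq C(W(f)+1)$. The bounds for $(g_t^c)$
and $(b_t)$ follow from Lemma \ref{L:product}.
\qed

\section{Products of powers of small homeomorphisms}\label{S:factor}

In this section we reduce an anchored isotopy to homeomorphisms supported
near finitely many disjoint arcs. We begin by showing that such arcs can
be shrunk by a power of a single small homeomorphism.

\subsection{Shrinking arcs}

\begin{lemma}\label{L:arcs}
Let $\gamma_1,\dots,\gamma_l$ be disjoint PL arcs in $M$ of width at most
$w$. There exist an $\eta$-small homeomorphism $X$, a positive integer
$m\leq C(w+1)$, and disjoint open neighbourhoods $O_i$ of the arcs, such
that each $X^m(O_i)$ has diameter less than $\eta$. The constant $C$ does
not depend on $l$.
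\end{lemma}

\begin{proof}
Put $m=\lceil4(w+1)/\eta\rceil$ and $R=[0,1]\times[0,m]$. Rescaling
contractions of the arcs gives maps $H_i\colon R\to M$ which parametrise
$\gamma_i$ on the bottom side, are constant on the top side, and are
$\eta/4$-Lipschitz in the second variable. As $n\geq5$, we can move these
maps by less than $\eta/10$, keeping the bottom sides fixed, so that they
become PL embeddings with disjoint images.

These discs have codimension at least three, so they are flat \cite{Ze}.
Thus the embeddings extend to disjoint embeddings of a neighbourhood of
$R\times\{0\}$ in $\B R^2\times\B R^{n-2}$. Choose a smooth function
$0\leq\chi\leq1$ which equals one on $R\times\{0\}$ and is supported very
close to it. Let $X$ be the time-one map of the vector field
$\chi\,\partial/\partial x_2$ in each of these charts, and the identity
elsewhere.

A vertical unit interval of $R$ has an image of diameter less than
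$\eta/2$. So $X$ is $\eta$-small if the support of $\chi$ is thin enough.
The power $X^m$ takes $\gamma_i$ to the image of the top side, whose
diameter is at most $\eta/5$. Any sufficiently small neighbourhoods $O_i$
will do.
\end{proof}

\subsection{Anchored isotopies}

\begin{proposition}\label{P:anchored}
The end of an anchored isotopy of width at most $w$ is a product of $5n+4$
powers of $3\eta$-small homeomorphisms, with exponents of absolute value
at most $C(w+1)$.
\end{proposition}

\begin{proof}
{\em Step 1: moving the support into a product.}
Let $(g_t)_{t\in[0,1]}$ be the isotopy and let $L$ be the $k$-skeleton
near which it is the identity. Let $L^*$ be the dual skeleton, of
dimension $n-k-1$. Let $\lambda\colon M\to[0,1]$ be the map, simplicial on
the barycentric subdivision, with $\lambda^{-1}(0)=L$ and
$\lambda^{-1}(1)=L^*$. For $0<a<b<1$, the set $\lambda^{-1}[a,b]$ is a PL
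product $\Sigma\times J$ of a closed $(n-1)$-manifold and an interval, and
each fibre $\{z\}\times J$ lies in a simplex. Consequently, a
homeomorphism which moves points only along these fibres is $\eta$-small.

Since $\dim L^*+\dim L<n$ and $2\dim L^*<n$, there is an $\eta$-small PL
homeomorphism $\theta$ with $\theta(L^*)\cap(L\cup L^*)=\emptyset$.
Pushing along the fibres gives an $\eta$-small PL homeomorphism $\kappa$
which takes the support of the isotopy into any prescribed neighbourhood
of $L^*$. So the conjugate of $(g_t)$ by $\theta\kappa$ has compact
support in the interior of such a product $\Sigma\times J$. This
conjugation costs two factors and changes the width by at most $C$. We
keep the notation $(g_t)$ for the conjugate.

{\em Step 2: a commutator.}
Choose $1=t_0>t_1>\dots>t_p=0$ so that each $g_{t_j}g_{t_{j-1}}^{-1}$ is
$\eta$-small. Reparametrise $J$ so that it contains $[0,p+1]$ in its
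interior and the isotopy is supported in $\Sigma\times(0,1)$. Let
$\varphi$ be a PL homeomorphism of $J$ which is the identity near the ends
and satisfies $\varphi(u)=u+1$ on $[0,p]$. Put $F(z,u)=(z,\varphi(u))$ and
extend $F$ by the identity. All powers of $F$ are $\eta$-small. Define
$$
\Psi_s:=\prod_{j=1}^pF^jg_{st_{j-1}}F^{-j},\qquad\Psi:=\Psi_1,\qquad
E:=\prod_{j=1}^pF^jg_{t_j}g_{t_{j-1}}^{-1}F^{-j}.
$$
In each product the factors have disjoint supports. Hence $E$ is
$3\eta$-small, and every track of $(\Psi_s)$ is $\eta$-close to a subpath
of a track of $(g_t)$. In particular $W(\Psi_s)\leq w+C$. Since
$F^{-1}\Psi F=\prod_{j=0}^pF^jg_{t_j}F^{-j}=g_1E\,\Psi$, we have
\begin{equation}\label{Eq:commutator}
g_1=F^{-1}\cdot\Psi F\Psi^{-1}\cdot E^{-1}.
\end{equation}

{\em Step 3: cutting $F$ into thin tubes.}
Triangulate $\Sigma$ finely. The open vertex stars of the barycentric
subdivision fall into $n$ families $\C D_1,\dots,\C D_n$ of pairwise
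disjoint sets. Each such star $D$ is an open cone, with vertex $z_D$. We
take the triangulation so fine that all the sets $\Psi(D\times\{u\})$ have
diameter less than $\eta$.

Let $\pi_1,\dots,\pi_n$ be a partition of unity on $\Sigma$ subordinate to
the unions of these families. For $0\leq i\leq n$ define a homeomorphism
$$
G_i(z,u):=\big(z,\ u+(\pi_1+\dots+\pi_i)(z)\,(\varphi(u)-u)\big),
$$
and put $F_i:=G_iG_{i-1}^{-1}$. Then $F=F_n\cdots F_1$. Moreover, $F_i$ is
a product of homeomorphisms with compact supports in the disjoint tubes
$D\times\OP{int}J$, where $D\in\C D_i$.

Fix $i$. The arcs $\gamma_D:=\Psi(\{z_D\}\times J)$, for $D\in\C D_i$, are
PL and disjoint. Each is obtained from an arc of diameter less than $\eta$
by the isotopy $(\Psi_s)$. By Lemma \ref{L:width}(2), their widths are at
most $4w+C$. Let $X$, $m$ and $O_D$ be given by Lemma \ref{L:arcs}.

Squeeze the cones $D$ towards their vertices, letting the squeezing fade
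out near the ends of $J$. This gives a homeomorphism $\zeta$ which
preserves every slice $D\times\{u\}$, is the identity outside the tubes,
and takes the part of the support of $F_i$ in $D\times J$ into
$\Psi^{-1}(O_D)$. By the choice of the triangulation of $\Sigma$, the
homeomorphism $V:=\Psi\zeta\Psi^{-1}$ is $\eta$-small. The homeomorphism
$$
Y:=X^m\,V\,(\Psi F_i\Psi^{-1})\,V^{-1}X^{-m}
$$
is a product of homeomorphisms supported in the disjoint sets $X^m(O_D)$,
so it is $\eta$-small as well. Thus
$\Psi F_i\Psi^{-1}=V^{-1}X^{-m}\,Y\,X^mV$ is a product of five powers of
the required kind. Together with \eqref{Eq:commutator} and Step 1, this
gives $5n+4$ powers.
\end{proof}

\subsection{Proof of Theorem \ref{T:factor}}\label{SS:proof_factor}
Choose $\eta$ with $3\eta\leq\varepsilon$ and
$(n+10)\eta\leq\varepsilon_0$. Apply Proposition \ref{P:split}, and then
apply Proposition \ref{P:anchored} to each of the $k+2$ anchored
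isotopies. We obtain the statement with $r=(k+2)(5n+4)+1$.
\qed

\section{Distortion in $\Homeo_0(M)$}\label{S:distortion}

\subsection{Passing to a finitely generated group}
The next lemma combines Anderson's commutator \cite{And} with the encoding
of Calegari and Freedman \cite{CF}. We recall the short proof.

\begin{lemma}\label{L:encode}
There is $\varepsilon>0$ such that every sequence $X_1,X_2,\dots$ of
$\varepsilon$-small homeomorphisms is contained in a finitely generated
subgroup of $\Homeo_0(M)$ in which $|X_j|=O(j)$.
\end{lemma}

\begin{proof}
By fragmentation, it is enough to treat a sequence supported in one round
ball $B_0$ of a chart. Let $B$ be a larger round ball. Choose a
homeomorphism $S$ supported in $B$ such that the sets $S^i(B_0)$,
$i\geq0$, are disjoint and shrink to a point. The infinite product
$A_j:=\prod_{i\geq0}S^iX_jS^{-i}$ is a homeomorphism supported in $B$, and
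$[A_j,S]=X_j$.

Similarly, choose $P$ with compact support in the chart such that the sets
$P^j(B)$, $j\geq0$, are disjoint and shrink to a point. Put
$A:=\prod_{j\geq1}P^jA_jP^{-j}$. Then $P^{-j}AP^j$ agrees with $A_j$ on
$B$, so $X_j=[P^{-j}AP^j,S]$. This is a word of length $4j+4$ in $A$, $P$
and $S$, which belong to $\Homeo_0(M)$ by the Alexander trick.
\end{proof}

\subsection{Proof of Theorem \ref{T:main}}\label{SS:proof_main}
We have already seen that a distorted element has zero stable
displacement. Conversely, suppose that $\bar\delta(f)=0$. By Lemma
\ref{L:iterate} there are positive integers $N_j$ such that
$$
W(f^{N_j})+1\leq N_j/j^2.
$$
Let $\varepsilon$ be as in Lemma \ref{L:encode}. Theorem \ref{T:factor}
gives
$$
f^{N_j}=X_{j,1}^{m_{j,1}}\cdots X_{j,r}^{m_{j,r}},\qquad
|m_{j,i}|\leq CN_j/j^2,
$$
with $\varepsilon$-small homeomorphisms $X_{j,i}$. The number $r$ does not
depend on $j$, so we may apply Lemma \ref{L:encode} to each of the $r$
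sequences $(X_{j,i})_j$. Adding $f$ to the generators, we obtain a
finitely generated group in which $|X_{j,i}|=O(j)$. In this group
$|f^{N_j}|=O(N_j/j)$. The sequence $|f^m|$ is subadditive, and therefore
$$
\lim_{m\to\infty}\frac{|f^m|}{m}=\inf_m\frac{|f^m|}{m}=0.
$$
\qed

\subsection{Proofs of the corollaries}\label{SS:corollaries}

\begin{proof}[Proof of Corollary \ref{C:escape}]
As the centre is trivial, every isotopy ending at $f^m$ lifts to one
ending at $\tilde f^m$. So a point as in the statement forces
$\bar\delta(f)>0$, and $f$ is undistorted.

Suppose that there is no such point, and let $\beta>0$. The function
$d(x,\tilde f^mx)$ descends to $M$, and the open sets
$\{d(x,\tilde f^mx)<\beta m\}$ cover $M$. Pass to a finite subcover. Every
forward orbit then splits into blocks of bounded length, on each of which
the average speed is less than $\beta$. Hence
$\delta(f^m)\leq\beta m+O(1)$. So $\bar\delta(f)=0$, and $f$ is distorted
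by Theorem \ref{T:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:torus}]
Fix a lift $\tilde f$ to $\B R^b\times P$. The change of the
$\B R^b$-coordinate under $\tilde f$ is a continuous function
$u\colon M\to\B R^b$. The corresponding function for $\tilde f^m$ is the
Birkhoff sum $u_m$, and the numbers $\|f^m\|_\alpha$ are the oscillations
of the coordinates of $u_m$.

Composing an isotopy with full rotations of the circle factors adds an
arbitrary integer vector to $u_m$. So $\delta(f^m)$ and
$\max_\alpha\|f^m\|_\alpha$ agree up to multiplicative and additive
constants. By Theorem \ref{T:main}, (1) and (2) are equivalent.

The maximum and the minimum of a coordinate of $u_m/m$ converge to the
maximum and the minimum of the integrals of that coordinate of $u$ over
the invariant probability measures. Hence (2) and (3) are equivalent.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:norm}]
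Write $f$ as a product of $\|f\|$ fragments and run their Alexander
isotopies in turn. Each track is a concatenation of $\|f\|$ paths, each
constant or contained in one of the fixed balls. This gives
$\delta(f)\leq C\|f\|$ and, by Lemma \ref{L:width}, $W(f)\leq C\|f\|$.

By fragmentation, sufficiently small homeomorphisms have uniformly bounded
norm. So Theorem \ref{T:factor} gives $\|f\|\leq C(W(f)+1)$. Applying
these inequalities to $f^m$ and using Lemma \ref{L:iterate}, we obtain the
estimates for the limit.
\end{proof}

\section{Low dimensions}\label{S:low}

\subsection{Proof of Theorem \ref{T:three}}\label{SS:proof_three}
The diffeomorphism will twist a solid torus $V$ which is null-homotopic in
$M$ but cannot be moved off a certain surface. Every isotopic copy of the
surface then determines a cocycle representing the generator of
$H^1(V;\B Z)$. This lets us measure the twisting as in \cite{GK}, although
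$\Homeo_0(M)$ does not preserve $V$.

{\em The construction.}
Since $H^1(M;\B Z)\neq0$, there is a closed connected two-sided
nonseparating smooth surface $\Sigma\subset M$. Choose one of minimal
genus. By the loop theorem it is $\pi_1$-injective, and hence so is
$M\setminus\Sigma$. Let $\widehat M\to M$ be the infinite cyclic cover
dual to $\Sigma$.

Let $U$ be a tubular neighbourhood of a simple closed curve crossing
$\Sigma$ once. Its preimage in $\widehat M$ is a tube
$\widehat U\cong\B R\times\B D^2$. Let $V\subset\OP{int}U$ be a closed
tubular neighbourhood of the Whitehead curve of the solid torus $U$. Thus
$V$ is null-homotopic in $U$, and its lifts $V_j\subset\widehat U$,
$j\in\B Z$, form a chain in which the cores of $V_0$ and $V_1$ have
linking number $\pm1$.

Identify $V$ with $\B R/\B Z\times\B D^2$. Let $\tau\colon\B D^2\to\B R$
be a smooth function which vanishes near the boundary and has $\tau(0)=1$.
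Define
$$
f(\vartheta,z):=(\vartheta+\tau(z),z)
$$
and extend $f$ by the identity. The nonconstant tracks of the obvious
isotopy ending at $f^m$ lie in $V$, and the lifts of $V$ to $\widetilde M$
are compact. Hence $\delta(f^m)$ is bounded, and so is $W(f^m)$ by Lemma
\ref{L:width}(3).

{\em Cuts.}
A {\bf cut} is a connected two-sided nonseparating surface properly
embedded in $V$. Let $h$ be a diffeomorphism homotopic to the identity
such that $h\Sigma$ is transverse to $\partial V$. We claim that some
component of $h\Sigma\cap V$ is a cut.

Suppose that all the components separate $V$. Then $H_1(V;\B Z)$ is
generated by loops in $V\setminus h\Sigma$. So there is such a loop
$\gamma$ winding $e\neq0$ times around $V$. Let $\gamma_j\subset V_j$ be
its lifts. The loop $\gamma$ is null-homotopic in $M$, and therefore in
$M\setminus h\Sigma$. The cover $\widehat M$ is trivial over
$M\setminus h\Sigma$, so $\gamma_0$ bounds a singular disc disjoint from
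$\gamma_1$. It also bounds a singular disc in $\widehat U$ whose
intersection number with $\gamma_1$ is $\pm e^2$. The two discs form a
cycle with nonzero intersection number with the null-homologous loop
$\gamma_1$. This is impossible, and the claim follows.

A cut $\Delta$ is dual to a generator of $H^1(V;\B Z)$, because some loop
crosses it exactly once. Its lifts divide the universal cover
$\widetilde V$ into consecutive regions. Numbering these regions defines a
$\B Z$-equivariant function $\B a_\Delta\colon\widetilde V\to\B Z$, up to
a constant; a lift of $\Delta$ is counted with the region following it. If
two cuts $\Delta$ and $\Delta'$ are disjoint, each lift of $\Delta'$ lies
between two consecutive lifts of $\Delta$. In this case
\begin{equation}\label{Eq:osc}
\OP{osc}(\B a_\Delta-\B a_{\Delta'})\leq1.
\end{equation}

{\em The estimate.}
We may assume that $\Sigma$ is transverse to $\partial V$. Fix a cut
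$\Delta\subset\Sigma\cap V$ and a parallel copy $\Sigma^+$ of $\Sigma$.
The elements $h$ with $h\Sigma\cap\Sigma^+=\emptyset$ form a neighbourhood
of the identity. So every element of $\Homeo_0(M)$ is a finite product of
them.

Fix a finitely generated subgroup containing $f$. We can write
$f^m=h_1\cdots h_l$, where each $h_i$ lies in this neighbourhood and
$l\leq C|f^m|$, with $C$ depending only on the generators. For
$g=h_1\cdots h_{i-1}$, the surface $g\Sigma^+$ is disjoint from both
$g\Sigma$ and $gh_i\Sigma$. We obtain surfaces
$$
\Sigma=\Sigma_0,\ \Sigma_1,\ \dots,\ \Sigma_{2l}=f^m\Sigma,
$$
all images of $\Sigma$ under $\Homeo_0(M)$, with consecutive ones
disjoint. Homeomorphisms of $M$ are uniform limits of diffeomorphisms
\cite{Mun}. So we may replace the intermediate surfaces by images of
$\Sigma$ under diffeomorphisms homotopic to the identity, transverse to
$\partial V$, keeping consecutive surfaces disjoint.

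By the claim, each $\Sigma_i$ contains a cut. At the two ends we choose
$\Delta$ and $f^m\Delta$. Summing \eqref{Eq:osc} gives
$$
\OP{osc}\big(\B a_\Delta-\B a_\Delta\circ\tilde f^{-m}\big)\leq2l,
$$
where $\tilde f$ is the lift of $f|_V$ which fixes the boundary of
$\widetilde V$. The function in brackets is $0$ on the boundary and $m$ on
the core. Hence $m\leq2C|f^m|$, and $f$ is undistorted.
\qed

\subsection{Proof of Proposition \ref{P:gradient}}\label{SS:proof_gradient}
Militon's criterion (\cite{Militon}; see \cite[Section 2.4]{MR}) states
that, on any compact manifold, $f$ is distorted if
$\|f^m\|\log\|f^m\|=o(m)$. So it suffices to show that the gradient flow
$(\phi_t)$ of a function $h$ satisfies $\|\phi_m\|=O(\sqrt m)$.

Put $v:=(|\nabla h|^2+m^{-2})^{1/2}$, and let $(\phi'_t)$ be the flow of
$\nabla h/v$, which has speed at most one. Then
$\phi_m(x)=\phi'_{T(x)}(x)$, where by the Cauchy--Schwarz inequality
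$$
T(x)=\int_0^mv(\phi_tx)\,dt\leq\sqrt{m\,\OP{osc}h}+1.
$$
For $s\in[0,1]$ let $g_s(x):=\phi'_{sT(x)}(x)$. This map fixes the
critical points. On any other orbit, parametrised by the time of
$(\phi'_t)$, it is a convex combination of the identity and an increasing
homeomorphism of $\B R$. So $g_s$ is a continuous bijection of $M$, hence
a homeomorphism. Moreover, $g_{s'}g_s^{-1}$ moves points by at most
$|s-s'|\max T$. Thus, for any fixed $\varepsilon>0$, the map $\phi_m=g_1$
is a product of $O(\sqrt m)$ homeomorphisms which are $\varepsilon$-small.
Fragmentation finishes the proof.
\qed

\end{document}
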